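\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title[Symmetric sets in Gauss space]{The isoperimetric problem for symmetric sets\\ in Gauss space of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in all sufficiently high dimensions and for every prescribed measure, the least Gaussian perimeter among centrally symmetric sets is attained by a round cylinder or by its complement. This is the symmetric Gaussian isoperimetric conjecture, known so far on the line and in the plane. For measure $1/2$ the only minimizers in these dimensions are the ball and its complement. We also find the sharp dimension-free inequality and apply it to even functions. The proofs rotate the set in additional variables and use Viana's isoperimetric theorem for real projective space.

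\medskip
\noindent\textsl{Key words:} Gaussian perimeter, symmetric sets, weighted isoperimetric inequalities, round cylinders, Poincar\'e inequality.
\end{abstract}
\maketitle

\section{Introduction}

Let $\gamma$ be the Gaussian measure on $\R^n$, with density $\phi(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$. The Gaussian perimeter of a set $E$ of locally finite perimeter is
\[
P(E)=\int_{\partial^*E}\phi\,d\cH^{n-1},
\]
and $P(E)=+\infty$ for other sets. We identify sets that differ by a null set, and call $E$ symmetric if $E=-E$. The problem studied here is
\begin{equation}\label{problem}
I_n(v)=\inf\{P(E):\ E\subset\R^n,\ E=-E,\ \gamma(E)=v\},\qquad 0<v<1 .
\end{equation}
Taking complements gives $I_n(v)=I_n(1-v)$, so we state the results for $v\ge 1/2$.

The round cylinder $C_k(r)=\{x_1^2+\dots+x_k^2<r^2\}$ has perimeter and measure
\[
f_k(r)=\frac{r^{k-1}e^{-r^2/2}}{2^{k/2-1}\Gamma(k/2)},\qquad F_k(r)=\int_0^r f_k .
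\]
We put $r_k=F_k^{-1}$ and $p_k(v)=f_k(r_k(v))$.

Problem \eqref{problem} goes back to Barthe \cite{Ba}. Heilman \cite{He} conjectured that it is solved by round cylinders and their complements; see also \cite[Conjecture 1.1]{Mi}. Our main result is the following.

\begin{theorem}\label{main}
There is $n_0$ such that, for all $n\ge n_0$ and $v\in[1/2,1)$,
\begin{equation}\label{conj}
I_n(v)=\min_{1\le k\le n}p_k(v).
\end{equation}
For $v=1/2$ the only minimizers are the centered ball and its complement. For $v>1/2$, apart from at most $n-1$ values of $v$, every minimizer is a round cylinder up to a rotation.
\end{theorem}

We first solve the problem in which the dimension is left free. Put
\[
J(v)=\inf_{k\ge1}p_k(v)\quad(v\ge 1/2),\qquad J(1-v)=J(v),
\]
and call $k$ \emph{optimal} for $v\geq 1/2$ if $p_k(v)=J(v)$.

\begin{theorem}\label{free}
{\rm (i)} Every symmetric set, in any dimension, satisfies $P(E)\ge J(\gamma(E))$. Each $v>1/2$ has an optimal index, and $J(1/2)=1/\sqrt\pi$.

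{\rm (ii)} Suppose that $v>1/2$ has only one optimal index $k$. If $E\subset\R^n$ is symmetric, $\gamma(E)=v$ and $P(E)=J(v)$, then $n\ge k$ and $E$ is a rotation of $C_k(r_k(v))$.
\end{theorem}

\begin{corollary}\label{range}
For every $n\ge2$, formula \eqref{conj} holds when $v\ge\frac12+(\pi(n-1))^{-1/2}$. Apart from at most $n-1$ of these values, every minimizer is a rotated round cylinder.
\end{corollary}

Two points remain open. We do not prove \eqref{conj} for $3\le n<n_0$ when all optimal indices exceed $n$ or $v=1/2$, and we do not compute $n_0$. Nor do we exclude further minimizers at the values of $v$ where two cylinders tie.

The closest earlier results are these. Barchiesi and Julin \cite{BJ} proved that strips are the minimizers when $v$ is close to $1$. La Manna \cite{LM} found the range in which balls are local minimizers. Heilman \cite{He} classified convex minimizers under integral conditions on the curvature. Milman \cite{Mi} recently proved the conjecture for $n=2$, using the rearrangement of Barchiesi, Cagnetti and Julin \cite{BCJ}.

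Our method resembles an idea of Brock, Chiacchio and Mercaldo \cite[Section 3.3]{BCM}. They absorb a rotated variable into the exponent of a weight $x_N^k$, and so carry an isoperimetric inequality from one dimension to another. Here we add rotated variables until a subset of $\R^n$ becomes a symmetric subset of a sphere. There we apply the theorem of Viana \cite{V}, stated as Theorem \ref{viana} below. All three results above depend on that theorem, which we quote without re-examining its proof.

Section 2 collects facts on cylinders and tubes. In Section 3 we let the number of added variables tend to infinity. This is the Poincar\'e limit, used for arbitrary sets in \cite{Bo}, \cite{ST}, and it gives Theorem \ref{free}(i) quickly. Its first order correction gives the equality cases. Near $v=1/2$ the optimal indices exceed $n$, so Theorem \ref{free} is not sharp in $\R^n$. Section 4 treats this range by adding two finite groups of variables, with sizes chosen so that the ball becomes an isoperimetric tube. Section 5 contains an application.

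\section{Cylinders and tubes}

\begin{lemma}\label{skew}
With $r=r_k(v)$ and $\mu=r-(k-1)/r$ we have $p_k'=-\mu$ and $p_kp_k''=-(2-\mu/r)<0$. Moreover $r_k(1/2)^2>k-1$, and $p_k(v)<p_k(1-v)$ for $v>1/2$.
\end{lemma}

\begin{proof}
Let $g=\log f_k$. Then $p_k'=g'$ and $p_kp_k''=g''=-1-(k-1)/r^2$. The rest is clear for $k=1$. For $k\ge2$ and $t<t_0=\max f_k$, let $a(t)<\sqrt{k-1}<b(t)$ solve $f_k=t$. We have
\[
\tfrac12 g'(a(t))^2=\int_t^{t_0}|g''(a(s))|\,\frac{ds}{s},
\]
and the same for $b$. Since $|g''|$ decreases, $|g'(a)|>|g'(b)|$. Hence
\[
F_k(a(t))=\int_0^t\frac{ds}{|g'(a(s))|}<\int_0^t\frac{ds}{|g'(b(s))|}=1-F_k(b(t)).
\]
At $t=t_0$ this gives $F_k(\sqrt{k-1})<1/2$. At $t=p_k(v)$ it gives $a(t)<r_k(1-v)<b(t)$, so that $p_k(1-v)>t$.
\end{proof}

In particular $J(v)=\inf_k\min\{p_k(v),p_k(1-v)\}$ is concave and continuous on $(0,1)$. The next proof counts sign changes, in the manner of van Zwet \cite{vZ}.

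\begin{lemma}\label{order}
If $k$ is optimal for $v$ and $j$ is optimal for $v'>v$, then $j\le k$.
\end{lemma}

\begin{proof}
Suppose $j>k$ and put $d=r_j-r_k>0$, so that $d'=1/p_j-1/p_k$. Then $d'(v)\le0\le d'(v')$. Let $w$ be any critical point of $d$, let $c=d(w)$, and set $G(r)=F_j(r+c)-F_k(r)$.

The derivative of $\log(f_j(r+c)/f_k(r))$ is $\frac{j-1}{r+c}-\frac{k-1}{r}-c$, which has at most two zeros. So $G'$ has at most three zeros, counted with multiplicity. The same holds for $G$, since $G(\infty)=0$. Now $G$ is positive near $0$ and near $\infty$, and it has a double zero at $r_k(w)$. Therefore $G>0$ elsewhere, that is, $d<c$ away from $w$.

Thus every critical point of $d$ is a strict global maximum. This contradicts $d'(v)\le0\le d'(v')$.
\end{proof}

\begin{lemma}\label{half}
We have $\pi^{-1/2}<p_k(1/2)\le\pi^{-1/2}+O(1/k)$.
\end{lemma}

\begin{proof}
With $a=k/2$ and $t=r^2/2$ we have $f_k=\sqrt2\,t^{a-1/2}e^{-t}/\Gamma(a)$. Stirling's formula at the maximum point $t=a-1/2$ gives the upper bound. The median of the gamma distribution with parameter $a$ is less than $ae^{-1/(3a)}$ by \cite{BP}, and it exceeds $a-1/2$ by Lemma \ref{skew}. Hence
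\[
\log\big(\sqrt\pi\,p_k(1/2)\big)\ge-\frac{a-1/2}{3a}+a\big(1-e^{-1/(3a)}\big)-\frac1{12a}\ge\frac1{36a}.\qedhere
\]
\end{proof}

Let $\Sp^N$ be the sphere of radius $\sqrt N$. Let $V_N$ and $P_N$ be its volume and perimeter, both divided by $\cH^N(\Sp^N)$. For integers $k,l\ge1$ with $k+l=N+1$ consider the tubes
\[
T_{k,l}(\theta)=\{(x,z)\in\Sp^N\subset\R^k\times\R^l:\ |x|<\sqrt N\sin\theta\},\qquad0<\theta<\pi/2 .
\]
The complement of $T_{k,l}(\theta)$ is congruent to $T_{l,k}(\pi/2-\theta)$. Viana proved that the isoperimetric regions of real projective space are tubular neighborhoods of projective subspaces. On the sphere this reads as follows.

\begin{theorem}[\cite{V}]\label{viana}
For every $w\in(0,1)$, the minimum $\mathcal I_N(w)$ of $P_N$ among symmetric subsets of $\Sp^N$ with $V_N=w$ is attained by a tube $T_{k,l}(\theta)$.
\end{theorem}

A tube that attains this minimum will be called isoperimetric.

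\begin{lemma}\label{bounded}
If $v\ne1/2$, there is $K$ such that $\min(k,l)\le K$ for all isoperimetric tubes, in all dimensions, whose volume is close enough to $v$.
\end{lemma}

\begin{proof}
The boundary of a tube is a product of spheres of radii $s_1,s_2$, and its Jacobi operator is $\Delta+(k-1)/s_1^2+(l-1)/s_2^2$. Let $k,l\geq2$. Harmonics of degree two on either factor are even and have mean zero. Their eigenvalues are $2k/s_1^2$ and $2l/s_2^2$. Since the second variation is nonnegative, $t=\tan^2\theta$ satisfies
\[
\frac{k-1}{l+1}\le t\le\frac{k+1}{l-1},\qquad\text{hence}\quad|k-tl|\le1+t .
\]
The volume of the tube is the probability that $X-tY<0$, where $X,Y$ are independent $\chi^2$ variables with $k$ and $l$ degrees of freedom. The mean of $X-tY$ is at most $(2k)^{-1/2}+(2l)^{-1/2}$ standard deviations from $0$. By the central limit theorem the volume tends to $1/2$ as $\min(k,l)\to\infty$.
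\end{proof}

\section{The dimension-free problem}

For $E\subset\R^n$ with $P(E)<\infty$ and outer normal $\nu$, we write
\[
\Sigma=\partial^*E,\qquad d\sigma=\phi\,d\cH^{n-1}|_\Sigma,\qquad\rho=|x|^2,\qquad h=x\cdot\nu .
\]
A bar denotes the average with respect to $\sigma$.

\subsection{Adding rotated variables}
For $N\ge n+2$ let $E_N=\{(x,z)\in\Sp^N:x\in E\}$. Integrating out the direction of $z$ leaves a half-sphere with the power weight $|z|^{N-n}$. Its projection onto $\R^n$ has density
\[
\phi_N=\frac{\Gamma(\frac{N+1}2)}{\Gamma(\frac{N+1-n}2)(\pi N)^{n/2}}\Big(1-\frac\rho N\Big)_+^{(N-n-1)/2}.
\]
The spherical gradient of a function $f(x)$ has squared length $|\nabla f|^2-(x\cdot\nabla f)^2/N$. Mollifying $1_E$ and using Reshetnyak's continuity theorem, we get
\begin{equation}\label{lift}
V_N(E_N)=\int_E\phi_N\,dx,\qquad P_N(E_N)\le\int\Big(1-\frac{h^2}N\Big)_+^{1/2}\frac{\phi_N}\phi\,d\sigma,
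\end{equation}
with equality for smooth sets. Stirling's formula gives, with $C=C(n)$,
\begin{equation}\label{expand}
\frac{\phi_N}\phi\le C,\qquad N\Big|\frac{\phi_N}\phi-1\Big|\le C(1+\rho^2),\qquad N\Big(\frac{\phi_N}\phi-1\Big)\to\frac\rho2-\frac{(\rho-n)^2}4 .
\end{equation}
The ball of radius $s$ in $\R^k$ lifts to a tube. Its perimeter $f_{k,N}(s)$ and volume $F_{k,N}(s)$ converge to $f_k$ and $F_k$ in $C^1_{\rm loc}(0,\infty)$.

\begin{proof}[Proof of Theorem \ref{free}(i)]
Let $\gamma(E)=v>1/2$ and $P(E)<\infty$. By \eqref{lift} and \eqref{expand}, $V_N(E_N)\to v$ and $\limsup P_N(E_N)\le P(E)$. Take an isoperimetric tube of volume $V_N(E_N)$. By Lemma \ref{bounded}, along a subsequence either $k$ or $l$ is constant and at most $K$. The perimeters of the tubes then tend to $p_k(v)$ or to $p_l(1-v)>p_l(v)$. Hence $P(E)\ge\min_{k\le K}p_k(v)$.

The number $K$ does not depend on $n$ or $E$, and it also serves for nearby volumes. Taking cylinders for $E$, we obtain
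\begin{equation}\label{local}
J=\min_{k\le K}p_k\quad\text{near }v .
\end{equation}
If $\gamma(E)=1/2$, add or remove a small centered ball so that the measure changes, and use the continuity of $J$. Finally $J(1/2)=\pi^{-1/2}$ by Lemma \ref{half}.
\end{proof}

\subsection{The equality cases}
We call $E$ stationary with multiplier $\mu$ if
\begin{equation}\label{stat}
\int(\operatorname{div}_\Sigma Z-x\cdot Z+\mu\,Z\cdot\nu)\,d\sigma=0\qquad\forall Z\in C_c^1(\R^n,\R^n).
\end{equation}
The left side is the first variation of $P+\mu\gamma$. For symmetric $E$ it vanishes on even fields, so only odd fields need to be tested. The choice $Z=g(\rho)x$ gives
\begin{equation}\label{radial}
\int(\rho-n+1-\mu h)\,g\,d\sigma=2\int(\rho-h^2)\,g'\,d\sigma .
\end{equation}
Dilations were used as test variations for this problem in \cite{He}, \cite{Mi}.

\begin{lemma}\label{dilation}
Let $\gamma(E)=v$, and let $E$ minimize $P(\cdot)-p_k(\gamma(\cdot))$ among symmetric sets of measure close to $v$. Put $r=r_k(v)$ and $\mu=r-(k-1)/r$. Then $E$ is stationary with multiplier $\mu$, $\int e^{\rho/4}d\sigma<\infty$, and
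\begin{equation}\label{second}
2\,\overline{h^2}-\mu\bar h\le\frac{P(E)}{p_k(v)}\Big(2-\frac\mu r\Big)\bar h^2 .
\end{equation}
\end{lemma}

\begin{proof}
Flows of odd fields preserve symmetry and $p_k'(v)=-\mu$, which gives \eqref{stat}. In \eqref{radial} take $g=e^{\rho/4}\eta(\rho/R)$ with a nonincreasing cutoff $\eta$. Then $g'\le g/4$, so
\[
\int(\rho/2-n+1-|\mu|\sqrt\rho)\,g\,d\sigma\le0 .
\]
Letting $R\to\infty$ proves the integrability. In particular \eqref{radial} holds for polynomials $g$.

For small $t$ we have
\[
P(e^tE)=\int e^{(n-1)t-(e^{2t}-1)\rho/2}d\sigma,\qquad\frac d{dt}\gamma(e^tE)=\int h\,e^{nt-(e^{2t}-1)\rho/2}d\sigma .
\]
By \eqref{radial} with $g=n-1-\rho$, the second derivative of $P+\mu\gamma$ at $t=0$ is
\[
\int\big[(n-1-\rho)(n-1-\rho+\mu h)-2\rho+\mu h\big]d\sigma=\int(\mu h-2h^2)\,d\sigma .
\]
By minimality this is at least $p_k''(v)(\int h\,d\sigma)^2$, which is \eqref{second}.
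\end{proof}

\begin{proof}[Proof of Theorem \ref{free}(ii)]
By \eqref{local}, $J=p_k$ near $v$. So Lemma \ref{dilation} applies, and $\mu>0$ by Lemma \ref{skew}. It gives
\begin{equation}\label{upper}
2\big(\overline{h^2}-\bar h^2\big)\le\mu\bar h\,(1-\bar h/r).
\end{equation}

\noindent{\sl Step 1: $\bar h\ge r$.} Since $\operatorname{div}((\rho-n)\phi\,x)=(2\rho-(\rho-n)^2)\phi$, formulas \eqref{lift} and \eqref{expand} show that $P_N(E_N)+\mu V_N(E_N)$ is at most
\[
P(E)+\mu v+\frac1N\int\Big[\frac{\rho-h^2}2-\frac{(\rho-n)(\rho-n-\mu h)}4\Big]d\sigma+o(1/N).
\]
By \eqref{radial} with $g=\rho-n$, and then with $g=1$, the integral equals
\[
\tfrac14\int(\rho-n)\,d\sigma=\tfrac14P(E)(\mu\bar h-1).
\]
For the ball of radius $r$ in $\R^k$ the same computation gives
\[
(f_{k,N}+\mu F_{k,N})(r)=P(E)+\mu v+\frac{P(E)}{4N}(\mu r-1)+o(1/N).
\]
Define $s_N$ by $F_{k,N}(s_N)=V_N(E_N)$. Then $s_N=r+O(1/N)$. As $(f_k+\mu F_k)'(r)=0$, the last formula remains true with $s_N$ in place of $r$ on the left.

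By the proof of part (i) and the uniqueness of $k$, the isoperimetric tube of volume $V_N(E_N)$ has first index $k$ for large $N$. Thus $f_{k,N}(s_N)\le P_N(E_N)$. Comparing the terms of order $1/N$ gives $\bar h\ge r$. By \eqref{upper}, $h=r$ almost everywhere on $\Sigma$.

\smallskip
\noindent{\sl Step 2: $E$ is a cylinder.} This is now clear if $n=1$, so let $n\geq2$. We have $|x|\ge r$ on $\Sigma$. Any change of $E$ in a small ball away from $0$ can be repeated in the opposite ball. Since $J$ is Lipschitz near $v$, $E$ is an almost minimizer of perimeter. By \cite{Ta} and elliptic regularity, $\Sigma$ is a smooth hypersurface, open in $\overline\Sigma$, and $\cH^{n-2}(\overline\Sigma\setminus\Sigma)=0$.

Let $B=\nabla\nu$ and $x^T=x-h\nu$. By \eqref{stat}, $\operatorname{tr}B=h-\mu=(k-1)/r$. Differentiating $Bx^T=\nabla h=0$ and using the Codazzi equations gives $\nabla_{x^T}B=rB^2-B$. Hence
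\[
x^T\cdot\nabla\operatorname{tr}B^j=j\,(r\operatorname{tr}B^{j+1}-\operatorname{tr}B^j).
\]
By induction, $\operatorname{tr}B^j=(k-1)r^{-j}$ for all $j\geq1$. So the principal curvatures are $1/r$, with multiplicity $k-1$, and $0$. In particular $k\le n$.

A connected hypersurface with these constant curvatures is an open piece of a round cylindrical surface $S$, or of a hyperplane if $k=1$. The identity $h=r$ puts the axis through the origin, or the hyperplane at distance $r$ from it. The singular set is too small to disconnect $S$, so $\Sigma$ contains almost all of $S\cup(-S)$. This set already has Gaussian area $p_k(v)=P(E)$. Thus $E$ is a rotation of $C_k(r)$ or of its complement, and $v>1/2$ excludes the complement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
Let $k\ge3$ be optimal for $v>1/2$. By Theorem \ref{free}, the ball of radius $r=r_k(v)$ solves \eqref{problem} in $\R^k$. The second variation along a harmonic of degree two gives $2k\ge k-1+r^2$; see \cite{LM} or the proof of \cite[Theorem 2.1]{BCM}. Thus $k-1<r_k(1/2)^2<r^2\le k+1$.

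The $\chi^2$ density with $k$ degrees of freedom is at most $\frac12(\pi(k-2))^{-1/2}$. Hence $v-\frac12<(\pi(k-2))^{-1/2}$. In the stated range all optimal indices are therefore at most $n$. By Lemma \ref{order}, at most $n-1$ such values of $v$ have two of them.
\end{proof}

\section{Measures close to one half. Proof of Theorem \ref{main}}

Throughout this section $n\to\infty$. The constants $C$, $c_0$ and the symbols $O$, $o$ are uniform in all other data.

We first locate the isoperimetric tubes ({\sl Step 1}). Then we choose an extremal set $E$ and estimate integrals over its boundary ({\sl Step 2}). We select a tube ({\sl Step 3}) and lift $E$ by a map that sends the ball to this tube ({\sl Step 4}). Theorem \ref{viana} then forces $E$ to be the ball ({\sl Step 5}).

\medskip
\noindent{\sl Step 1: Tubes of nearly half volume.}
For real $k,l>1$ put
\[
M=k+l-2,\qquad\lambda=\frac1M,\qquad\beta=\frac{l-k}{\sqrt{(k-1)(l-1)M}} .
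\]
Then $\beta^2+4\lambda=\frac1{k-1}+\frac1{l-1}$. The area of $\partial T_{k,l}(\theta)$ is proportional to $\sin^{k-1}\theta\cos^{l-1}\theta$. Let $\theta_*$ be its maximum point and $u=\sqrt M(\theta-\theta_*)$. The area is then proportional to $e^{-W(u)}$, where $W(0)=0$ and
\[
W'=\frac{S(2S'+\beta S)}{S'^2-\lambda S^2+\beta SS'},\qquad S(u)=\frac{\sin(\sqrt\lambda u)}{\sqrt\lambda}.
\]
Thus $W$ is analytic in $(u,\beta,\lambda)$, $W''\geq1$, and
\[
W=u^2-\tfrac13\beta u^3+(\tfrac14\beta^2+\tfrac23\lambda)u^4+\cdots .
\]
The values $\lambda=0$, $\beta=(k-1)^{-1/2}$ correspond to $l=\infty$ and describe $f_k$.

Let $L(y,\beta,\lambda)$ be the logarithm of the probability density proportional to $e^{-W}$, evaluated at its quantile $\frac12+y/\sqrt\pi$. Up to a constant depending only on $M$, this is the logarithm of the perimeter of the tube of that volume. By Laplace's method $L$ is of class $C^6$ near the origin, for $\lambda\geq0$. It is even in $(y,\beta)$. To leading orders, $\int e^{-W}=\sqrt\pi(1-\beta^2/12-\lambda/2)$ and the quantile is $u=y+\beta/6$. Hence
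\begin{equation}\label{L}
L=L(0,0,\lambda)+\frac{\beta^2}{12}-\Big(y+\frac\beta6\Big)^2+R,\qquad D^2_{(y,\beta)}R=O(y^2+\beta^2+\lambda).
\end{equation}

So $L$ is strictly convex in $\beta$ on a fixed interval around $0$. A given small $\beta$ is its minimum point exactly when
\[
y=y^*(\beta,\lambda)=\tfrac13\beta\,(1+O(\beta^2+\lambda)).
\]
At this volume $u=O(|\beta|)$ and $W'(u)=\beta(1+O(\beta^2+\lambda))$, and both are $C^1$ functions of $(\beta,\lambda)$.

The tubes not covered by that interval have $\min(k,l)$ bounded. By Lemma \ref{half} they are not isoperimetric when $N$ is large and $y$ is small. We draw three conclusions.

(a) For large integers $k,l$, the tube $T_{k,l}$ with $y=y^*(\beta,\lambda)$ is isoperimetric.

(b) Let $N\ge n$ and $y=O(n^{-1/2})$. The values of $\beta$ near $3y$ that come from integers are $O(n^{-3/2})$ apart. So isoperimetric tubes have $\beta=3y+O(n^{-3/2})$, and
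\begin{equation}\label{slope}
\frac d{dy}\log\mathcal I_N\Big(\frac12+\frac y{\sqrt\pi}\Big)=-3y+O(n^{-3/2})\quad\text{a.e.}
\end{equation}

(c) Let $v^*(k)=\frac12+\pi^{-1/2}y^*((k-1)^{-1/2},0)$ and $\bar v=v^*(n+\frac14)$. Since $\partial_\beta^2L=\frac19+o(1)$, the only optimal index for $\bar v$ is $n$. Also $v^*(n)-\bar v\geq c_0n^{-3/2}$.

For $v\ge\bar v$, Theorem \ref{main} follows from (c), Lemma \ref{order} and Theorem \ref{free}. It remains to show that the ball is the only minimizer for $1/2\le v<\bar v$, up to complementation when $v=1/2$.

\medskip
\noindent{\sl Step 2: An extremal set.}
Minimize
\begin{equation}\label{gap}
P(E)-p_n\big(\max\{\gamma(E),1-\gamma(E)\}\big)
\end{equation}
among symmetric sets with $1-\bar v\le\gamma(E)\le\bar v$. A minimizer exists by compactness, and the minimum is at most $0$. At the two extreme measures \eqref{gap} is nonnegative, by (c). So it suffices to prove that a minimizer $E$ with $v=\gamma(E)\in[1/2,\bar v)$ is a ball or, if $v=1/2$, the complement of one.

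Put
\[
r=r_n(v),\qquad\eps=\frac1{\sqrt2\,r},\qquad b=r^2-n+1,\qquad\Delta=1-\frac{P(E)}{p_n(v)}\ge0 .
\]
Step 1 with $\lambda=0$ shows that $\eps^2\sim1/(2n)$ and $\frac13-o(1)\le b\le1+O(1/n)$.

If $v>1/2$, then $E$ is stationary with $\mu=b/r$ by Lemma \ref{dilation}, and \eqref{second} gives $\bar h\ge0$. If $v=1/2$, the first variations satisfy $|\delta P|\le(b/r)|\delta\gamma|$. So $E$ is stationary with $|\mu|\le b/r$, and we pass to the complement if $\bar h<0$. In both cases
\begin{equation}\label{signs}
|\mu|\le b/r,\qquad\bar h\ge0 .
\end{equation}

Write $x=re^{\eps\xi}\omega$ with $|\omega|=1$. Then $f_n(|x|)=p_n(v)e^{-U(\xi)}$, where
\[
U(\xi)=b\eps\xi+\frac{e^{2\eps\xi}-1-2\eps\xi}{4\eps^2}=b\eps\xi+\frac{\xi^2}2+\frac{\eps\xi^3}3+\frac{\eps^2\xi^4}6+\cdots .
\]
On $\Sigma$ put
\[
c=\nu\cdot\omega,\qquad d\alpha=\frac{d\sigma}{f_n(|x|)},\qquad\cE=\int_{|\xi|\le3}(\xi^2+1-c)\,d\alpha .
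\]
Note that $\int e^{-U}d\alpha=1-\Delta$, so $\cE\le C$. For a function $R(\xi,c)$ on $\R\times[-1,1]$ let
\[
\|R\|=\|R\|_{C^2([-3,3]\times[-1,1])}+\sup e^{|\xi|}|R| .
\]

\begin{lemma}\label{integrals}
We have $\int_{|\xi|>3}e^{-|\xi|/2}d\alpha\le C\cE$ and
\begin{equation}\label{Rest}
\Big|\int R\,d\alpha-R(0,1)\Big|\le C\|R\|(\cE+\Delta).
\end{equation}
\end{lemma}

\begin{proof}
We have $U'=\eps(\rho-n+1)$. For a Lipschitz function $\chi(\xi)$ with compact support, \eqref{radial} with $g=e^U\chi$ becomes
\[
\int\big[(c^2U'-\tilde\mu c)\chi-(1-c^2)\chi'\big]d\alpha=0,\qquad\tilde\mu=\eps\mu re^{\eps\xi}.
\]
For $|\xi|\ge2$, $U'$ has the sign of $\xi$ and $|U'|\ge1$. By \eqref{signs}, also $\tilde\mu^2\le C\eps^2|U'|$ there. Hence $\operatorname{sgn}(\xi)(c^2U'-\tilde\mu c)\ge c^2/2-C\eps^2$.

Take $\chi$ odd, zero on $[0,2]$, linear on $[2,3]$, and equal to $(e^{-\xi/2}-t)_+$ for $\xi\ge3$. The integrand is at least $|\chi|/4$ for $|\xi|>3$, and at least $-C$ for $2\le|\xi|\le3$. Letting $t\downarrow0$ gives the first claim.

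Put $\ell=\int_{|\xi|\le3}\xi\,d\alpha$. Taylor expansion of $R-R(0,1)e^{-U}$ at $(0,1)$ reduces \eqref{Rest} to the bound $|\ell|\le C(\cE+\Delta)$.

Let $m(\xi)\in[0,1]$ be the fraction of the sphere of radius $re^{\eps\xi}$ that lies in $E$. The measure $-m'$ is the image of $c\,d\alpha$ under $\xi$. Put $m_+=m(3^+)$ and $m_-=1-m((-3)^-)$. Then
\[
m_++m_-=1-\int_{|\xi|\le3}c\,d\alpha=\Delta-b\eps\ell+O(\cE).
\]
Let $V(\xi)=F_n(re^{\eps\xi})$. We have $V'\le Ce^{-|\xi|}$ and $V'(0)\to(2\pi)^{-1/2}$. The volume constraint says that $\int(m-1_{\{\xi<0\}})V'd\xi=0$. By the first claim, the range $|\xi|>3$ contributes $O(\cE+m_++m_-)$. An integration by parts on $[-3,3]$ then gives
\[
\int_{|\xi|\le3}(V-v)\,c\,d\alpha=O(\cE+m_++m_-).
\]
The left side is $V'(0)\ell+O(\cE)$. Hence $|\ell|\le C(\cE+\Delta+\eps|\ell|)$, as required.
\end{proof}

\noindent{\sl Step 3: Choice of the tube.}
For a tube $T_{k,l}(\theta_0)$ with $k\ge n$ define
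\begin{gather*}
\delta=\frac{\sin^2\theta_0}{1+\cos^2\theta_0},\qquad a=\frac1{\sqrt{1-\delta^2}},\qquad\varrho_0=\sqrt{\frac nk},\\
\vartheta=a\varrho_0-1,\qquad b_1=\frac{l-1}{\cos\theta_0}-M\cos\theta_0 .
\end{gather*}
The numbers $\varrho_0b_1-b$ and $\vartheta$ will measure the mismatch between the tube and the ball at first and third order.

\begin{lemma}\label{choice}
Let a sign be given. There is an isoperimetric tube with $k\ge n$ such that
\[
\frac{c_0}n\le\delta\le\frac29+o(1),\qquad\varrho_0b_1=b+O(\delta^2\eps^2),\qquad\vartheta=o(\delta),
\]
and such that either $\vartheta=o(\delta\eps)$ or $\vartheta$ has the given sign. Its volume is $\frac12+y_0/\sqrt\pi$, where $3y_0=\sqrt2\,b\eps(1+o(1))$.
\end{lemma}

\begin{proof}
Fix an integer $k\in[n,2n]$. Let $t=(k-1)/(l-1)$ run over the real interval $[0,2/3]$, and always take the volume given by $y^*$. Then $\delta$ is comparable to $t$ and ranges from $0$ to $\frac14+o(1)$. Since $b_1=\sqrt M\sin\theta_0\,W'$, Step 1 shows that $b_1$ is uniformly Lipschitz in $t$ and that
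\[
b_1=2\cos\theta_0-1/\cos\theta_0+O(1/n)=a(1-3\delta)+O(1/n).
\]
Put $\delta_0=(1-b)/3\le\frac29+o(1)$ and $\vartheta_0=\varrho_0(1-\delta_0^2)^{-1/2}-1$.

Suppose that $\varrho_0b_1>b$ at $t=0$. At $t=2/3$ the opposite inequality holds, so $\varrho_0b_1=b$ for some $t$. Rounding $l$ to an integer changes $t$ by $O(\delta^2/n)$. By (a) this gives an isoperimetric tube with $\varrho_0b_1=b+O(\delta^2\eps^2)$. It satisfies $(1+\vartheta)(1-3\delta)=1-3\delta_0+O(1/n)$. Since $|da/d\delta|\le1/3$, we obtain, with an absolute constant $C_0\geq1$,
\begin{equation}\label{theta}
3|\delta-\delta_0|\le|\vartheta|+C_0/n,\qquad|\vartheta-\vartheta_0|\le|\vartheta|/9+C_0/n .
\end{equation}

If $\delta_0\le n^{-2/3}$, take $k=n$. At $t=0$ we have $b_1=r_n(v^*(n))^2-n+1$, which by (c) exceeds $b$ by at least a constant times $1/n$. So the tube exists, and $\delta\ge c_0/n$ by the Lipschitz bound. By \eqref{theta}, $\delta=O(n^{-2/3})$. Hence $\vartheta=a-1=O(\delta^2)=o(\delta\eps)$.

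Now let $\delta_0>n^{-2/3}$. As $k$ increases from $n$, the number $\vartheta_0$ starts positive and decreases by steps smaller than $1/n$. Choose $k$ so that $\vartheta_0$ has the given sign and $2C_0\le n|\vartheta_0|\le2C_0+1$. This can fail only for the positive sign, when $\vartheta_0<2C_0/n$ at $k=n$. In that case take $k=n$, so that $\vartheta=a-1>0$. At $t=0$ we have $\varrho_0b_1\ge1-\delta_0^2-O(1/n)>b$, so the tube exists. By \eqref{theta}, $\vartheta$ has the given sign, $\vartheta=O(1/n)$ and $\delta=\delta_0+O(1/n)$.

Finally $3y_0\sim W'\sim b_1/\sqrt k\sim b/\sqrt n$.
\end{proof}

Fix such a tube, prescribing the sign of $\int\xi^3e^{-\xi^2/2}d\alpha$. Together with Lemma \ref{integrals}, this ensures that
\begin{equation}\label{cubic}
-\eps\vartheta\int\xi^3e^{-\xi^2/2}d\alpha\le o(\delta\eps^2)\,\cE .
\end{equation}
Put $\kappa=1-\varrho_0^2\geq0$. Then $\kappa=\delta^2+O(\vartheta)=O(\delta)$.

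\medskip
\noindent{\sl Step 4: The lifted set.}
Write the points of $\Sp^N\subset\R^n\times\R^{k-n}\times\R^l$ as
\[
\sqrt N\,\big(\varrho\sin\theta\,\omega,\ \sqrt{1-\varrho^2}\sin\theta\,\omega',\ \cos\theta\,\omega''\big)
\]
with unit vectors $\omega,\omega',\omega''$. Under $V_N$ the variables $\varrho,\theta,\omega$ are independent. The variable $\varrho^2$ has the beta distribution with parameters $n/2$ and $(k-n)/2$, and $\varrho=1$ if $k=n$. We write $\mathbb E$ for the mean in $\varrho$.

Let $\tau=\log\tan\frac\theta2-\log\tan\frac{\theta_0}2$, and let $A_0$ be the perimeter of our tube. Write $A_0e^{-U_1(\tau)}$ for the perimeter of $T_{k,l}(\theta)$, extended by $0$ beyond $\theta=\pi/2$. Put
\[
\psi(\varrho)=\max\{\varrho,\tfrac12\},\qquad T(\xi)=\xi+\eps^2\Big(\frac{\delta\xi}{20}+\frac{\kappa\xi^3}6\Big).
\]
Let $E'\subset\Sp^N$ consist of the points for which $re^{\eps\xi}\omega\in E$, where $\xi$ solves
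\[
\tau=\eps\,\psi(\varrho)\,T(\xi).
\]
The set $E'$ is symmetric, and the ball of radius $r$ lifts to $T_{k,l}(\theta_0)$.

The normalized integral of $|\nabla f|$, for a function $f(\tau,\varrho,\omega)$, is
\[
A_0\,\mathbb E\iint e^{-U_1}\big(f_\tau^2+(1-\varrho^2)f_\varrho^2+\varrho^{-2}|\nabla_\omega f|^2\big)^{1/2}d\tau\,d\omega,
\]
where $d\omega$ has mass one. The map to $(\xi,\omega)$ is locally Lipschitz outside a closed $\cH^{N-1}$-null set. Changing variables and approximating as in \eqref{lift}, we get $P_N(E')\le A_0\int\Lambda\,d\alpha$, where
\[
\Lambda(\xi,c)=\mathbb E\Big[e^{-U_1(\eps\psi T)}\Big(c^2\big(1+\eps^2T^2(1-\varrho^2)\psi'^2\big)+(1-c^2)\frac{T'^2\psi^2}{\varrho^2}\Big)^{1/2}\Big].
\]
Let $V_1(\xi)$ be the volume of the lift of the ball of radius $re^{\eps\xi}$, and put $X=V_1-V$. Since $X$ vanishes at $\pm\infty$, an integration by parts gives
\begin{equation}\label{vol}
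V_N(E')-V_N(T_{k,l}(\theta_0))=\int cX\,d\alpha-X(0).
\end{equation}

\begin{lemma}\label{expansion}
There are $R_1,R_2$ with $\|R_1\|=o(\delta\eps^2)$, $R_1(0,1)=0$ and $\|R_2\|=o(\delta\eps)$, such that
\begin{align*}
\Lambda&=e^{-U}+e^{-\xi^2/2}\Big[-\frac{\eps\vartheta\xi^3}3-\frac{\eps^2\kappa\xi^2}2+\frac{\eps^2\delta}{20}(1-c^2-\xi^2)\Big]+R_1,\\
X&=\frac{\delta\eps}{\sqrt{2\pi}}\,e^{-\xi^2/2}+R_2 .
\end{align*}
\end{lemma}

\begin{proof}
We have $U_1'=(l-1)/\cos\theta-M\cos\theta$ and $d\cos\theta/d\tau=-\sin^2\theta$, so $U_1$ is convex. With $s^2=M\sin^2\theta_0=k-1+b_1\cos\theta_0$,
\[
U_1'=s^2\,\frac{\cos^2\theta_0-\cos^2\theta}{\sin^2\theta_0\cos\theta}+b_1\frac{\cos\theta_0}{\cos\theta}.
\]
Near $\tau=0$ the two fractions are analytic in $(\tau,\delta)$. At $\delta=0$ they equal $e^{2\tau}-1$ and $1$. Differentiating at $\tau=0$ gives
\[
U_1=b_1\tau+(k-1+ab_1)\tau^2+s^2\big(\tfrac23a\tau^3+(a^2-\tfrac23)\tau^4+\cdots\big)+O(\delta|\tau|^3).
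\]
The omitted terms differ from those for $\delta=0$ by $O(\delta|\tau|^5)$. By Lemma \ref{choice}, $\varrho_0^2s^2=r^2+O(\delta)$ and $\varrho_0^2(k-1+ab_1)=r^2+\kappa+o(\delta)$. So for $|\xi|\le\eps^{-1/10}$,
\begin{equation}\label{U1}
U_1(\eps\varrho_0\xi)=U(\xi)+\frac{\eps\vartheta\xi^3}3+\eps^2\kappa\Big(\xi^2+\frac{\xi^4}3\Big)+o(\delta\eps^2)(1+|\xi|^5).
\end{equation}
The beta distribution gives, for $\zeta=\varrho^2/\varrho_0^2-1$,
\[
\mathbb E\zeta=0,\qquad\mathbb E\zeta^2=4\kappa\eps^2(1+O(\eps^2)),\qquad\mathbb E|\zeta|^3=O(\kappa\eps^3).
\]

Since $\delta\ge c_0/n$, terms of norm $O(\eps^{10})$ may be discarded. This disposes of the event $|\zeta|>\eps^{1/2}$, whose probability is smaller than any power of $\eps$, while each negative moment of $\varrho$ stays bounded. It also disposes of the range $|\xi|>\eps^{-1/10}$. Indeed, by $\psi\ge1/2$ and the convexity of $U$ and $U_1$, all the functions involved are $O(e^{-2|\xi|})$.

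In the remaining range $\psi=\varrho$, and we apply Taylor's formula. Relative to $e^{-U_1(\eps\varrho_0\xi)}$ there are three corrections:
\begin{itemize}
\item averaging in $\varrho$ contributes $\frac18\xi^4\,\mathbb E\zeta^2$, that is, $\frac12\eps^2\kappa\xi^4$;
\item replacing $\xi$ by $T$ in the exponent contributes $-\eps^2(\frac1{20}\delta\xi^2+\frac16\kappa\xi^4)$;
\item the square root contributes $\eps^2\big[\frac12c^2\kappa\xi^2+(1-c^2)(\frac1{20}\delta+\frac12\kappa\xi^2)\big]$.
\end{itemize}
The error is $O(\delta\eps^3)e^{-\xi^2/4}$. For $|\xi|\le3$ the integrand is smooth in $(\xi,c)$, and the same bounds hold for two derivatives. Adding \eqref{U1}, the terms in $\xi^4$ cancel and the first formula follows. Also $\Lambda(0,1)=1$.

Next, $V_1'$ is proportional to $T'\,\mathbb E[\psi e^{-U_1}\sin\theta]$, and $V'$ is proportional to $e^{\eps\xi-U}$. We have $\log(\sin\theta/\sin\theta_0)=\tau\cos\theta_0+O(\delta\tau^2)$ and $\varrho_0\cos\theta_0=(1+\vartheta)(1-\delta)$. Both $V_1'$ and $V'$ have integral one. Hence
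\[
X'=-\frac{\delta\eps}{\sqrt{2\pi}}\,\xi e^{-\xi^2/2}
\]
up to a term of norm $o(\delta\eps)$. Integrating gives the second formula.
\end{proof}

\noindent{\sl Step 5: $E$ is a ball.}
Put
\[
\cD=\int(1-c)\,e^{-\xi^2/2}d\alpha,\qquad\mathcal M=\int\xi^2e^{-\xi^2/2}d\alpha .
\]
By Lemma \ref{integrals}, $\cD+\mathcal M$ is comparable to $\cE$. The inequality $\bar h\ge0$ means that $\int c\,e^{\eps\xi-U}d\alpha\ge0$. Since $\int e^{-U}d\alpha\le1$ and $\int e^{-|\xi|}d\alpha\le C$, it follows that $\cD\le1+o(1)$.

Lemmas \ref{integrals} and \ref{expansion}, inequality \eqref{cubic} and $1-c^2\le2(1-c)$ give
\begin{equation}\label{above}
\log\frac{P_N(E')}{A_0}\le\int\Lambda\,d\alpha-1\le-\Delta+\frac{\delta\eps^2}{20}(2\cD-\mathcal M)+o(\delta\eps^2)(\cE+\Delta).
\end{equation}
Write $V_N(E')=\frac12+y/\sqrt\pi$. By \eqref{vol} and the same lemmas,
\[
y-y_0=-\frac{\delta\eps}{\sqrt2}\,\cD+o(\delta\eps)\,\cE+O(\eps)\Delta .
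\]
Our tube is isoperimetric, so $A_0=\mathcal I_N(\frac12+y_0/\sqrt\pi)$. Integrating \eqref{slope} from $y_0$ to $y$, we obtain
\begin{equation}\label{below}
\begin{split}
\log\frac{P_N(E')}{A_0}&\ge\tfrac32(y_0^2-y^2)-C\eps^3|y-y_0|\\
&=\delta\eps^2\cD\big(b-\tfrac34\delta\cD\big)+o(\delta\eps^2)\,\cE+O(\eps^2)\Delta .
\end{split}
\end{equation}
Now $b-\frac34\delta\cD\ge\frac13-\frac16-o(1)$. Comparing \eqref{above} with \eqref{below} gives
\[
\frac\Delta2+\delta\eps^2\Big(\frac{\cD}{15}+\frac{\mathcal M}{20}\Big)\le o(\delta\eps^2)(\cD+\mathcal M).
\]
For large $n$ this forces $\Delta=\cD=\mathcal M=0$. So $\Sigma$ lies on the sphere of radius $r$ and $\nu=\omega$ there. Hence $E$ is the ball, and Theorem \ref{main} is proved.\qed

\section{Application to even functions}

\begin{corollary}
Let $f$ be an even, locally Lipschitz function on $\R^n$ with median $m$. Then
\[
\int|f-m|\,d\gamma\le\frac{\sqrt\pi}2\int|\nabla f|\,d\gamma,
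\]
and no smaller constant works in all dimensions. For fixed $n\ge n_0$ the best constant is $1/(2p_n(1/2))$.
\end{corollary}

\begin{proof}
By concavity, $J(v)\ge2J(1/2)\min(v,1-v)$. For $n\ge n_0$ the function $I_n$ is also concave, by \eqref{conj} and Lemma \ref{skew}. So $I_n(v)\ge2p_n(1/2)\min(v,1-v)$. Apply these bounds to the symmetric sets $\{f>t\}$ and use the coarea formula. For sharpness, approximate the indicator of the ball of measure $1/2$ and use Lemma \ref{half}.
\end{proof}

Without symmetry the best constant is $\sqrt{\pi/2}$, so the dimension-free gain is exactly a factor $\sqrt2$.

\end{document}
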